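\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{eje}[teo]{Example}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\H{\mathcal H}
\def\A{\mathcal A}
\def\E{\mathcal E}
\def\L{\mathcal L}
\def\K{\mathcal K}
\def\U{\mathcal U}
\def\Ca{\mathcal C^{\alpha}}
\def\ve{\varepsilon}
\def\htop{h_{\mathrm{top}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\re}{Re}

\title{Phase transitions for the Teichm\"uller flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We develop thermodynamic formalism for the Teichm\"uller flow on an arbitrary $\mathrm{SL}(2,\R)$-orbit closure of translation surfaces. We prove that a bounded H\"older potential has at most one equilibrium measure, and that the pressure is real analytic near a potential exactly when it exceeds the pressure at infinity. In that case the equilibrium measure exists and is exponentially mixing. We also construct potentials for which a phase transition occurs.
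\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to describe the equilibrium measures and the pressure function of the Teichm\"uller flow. The model is the theory of Bowen and Ruelle \cite{br}: on a basic set of an Axiom A flow, each H\"older potential has exactly one equilibrium measure and the pressure is real analytic. Without compactness this picture changes. Iommi and Jordan \cite{ij} showed that suspension flows over countable Markov shifts can have phase transitions, and they located them for potentials dominated by the roof function. For geodesic flows in negative curvature the deciding quantity turned out to be the pressure at infinity \cite{irv,gnst}.

The Teichm\"uller flow is the first motivating example mentioned in \cite{ij}, but what is known about it concerns the zero potential. Bufetov and Gurevich \cite{bg} proved that the Masur--Veech measure is the only measure of maximal entropy on a component of a stratum of abelian differentials, and Hamenst\"adt \cite{ha} treated quadratic differentials. Exponential mixing of this measure is due to Avila, Gou\"ezel and Yoccoz \cite{agy} and to Avila and Resende \cite{ar}. Avila and Gou\"ezel \cite{ag} extended it to all affine measures. Paulin, Pollicott and Schapira ask for the existence, uniqueness and construction of Gibbs measures for the Teichm\"uller flow in the tenth open problem of \cite{pps}. We do not know of an earlier uniqueness result for general H\"older potentials.

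Our main result, Theorem \ref{main}, holds on every $\mathrm{SL}(2,\R)$-orbit closure and for every bounded potential $\phi$ that is H\"older for the metric of \cite{agy}. It says that $\phi$ has at most one equilibrium measure, with no recurrence assumption. It also says that the pressure $P$ is real analytic near $\phi$ if and only if $P(\phi)$ is larger than the pressure at infinity $P_\infty(\phi)$. This inequality holds for an open and dense set of potentials, and it implies that the equilibrium measure exists and mixes exponentially. On a component of a stratum it holds as soon as $\sup\phi-\inf\phi<1$ (Example \ref{small}). For positive potentials vanishing at infinity, Theorem \ref{line} gives the same phase diagram as the main theorem of \cite{ij}, and Example \ref{one} shows that the transition does take place.

The existing symbolic results do not apply directly. Stable vectors need not contract during an excursion to the thin part of moduli space, so the distortion of the induced potential is only bounded by a multiple of the length of the excursion. We therefore have neither the local H\"older condition of \cite{ij} nor the Bowen property assumed in the recent theory of Climenhaga, Thompson and Wang \cite{ctw}. Moreover, no section of the flow is known in advance to be visited by all the relevant measures. We start from the Rauzy--Veech sections used in \cite{agy,bg} (see \cite{ade} for a Markov model of affine measures). We then induce a second time, at the moments that are far from all long excursions. This is in the spirit of the towers of \cite{cl} and of the Pesin blocks of \cite{bcs}, but it yields a \emph{first} return map which is a full shift. For mixing we follow Dolgopyat \cite{do}, measuring scales by cylinders as in Stoyanov \cite{st}. Our measures need not be doubling and our branches are not conformal. We deal with the first point by a stopping time argument (compare \cite{tz}), and with the second by using the symplectic structure.

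The paper is organised as follows. Section 2 collects the results we need on full shifts and on translation surfaces, and codes the flow. In Section 3 we define the pressure and build the inducing scheme. Section 4 contains the two theorems and their proofs, apart from exponential mixing, which occupies Section 5. Section 6 gives examples. In Section 7 we discuss quadratic differentials and what remains open.

\section{Preliminaries}

Throughout, $C$ and $c$ are positive constants that may change from line to line, and $a\asymp b$ means $c\le a/b\le C$.

\subsection{Thermodynamic formalism for the full shift}

Let $\Sigma$ be the one-sided full shift on a finite or countable alphabet, with shift map $\sigma$. We write $[w]$ for the cylinder of a word $w$, $|w|$ for its length, and $x\wedge y$ for the longest common prefix of $x$ and $y$. For $\psi:\Sigma\to\R$ let $\psi_n$ be the $n$-th Birkhoff sum, $P_\sigma(\psi)$ the Gurevich pressure, and
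\[
V_n(\psi)=\sup\{|\psi(x)-\psi(y)|:|x\wedge y|\ge n\}.
\]
For $0<\theta<1$ let $\Lip_\theta$ be the space of functions with $\|f\|_\theta=\sup|f|+\sup_{n\ge1}\theta^{-n}V_n(f)<\infty$. The next statement gathers results from \cite{ad,bs,mu,sa1,sa2}.

\begin{teo}\label{shift}
Suppose that $V_n(\psi)\le K\theta^n$ for all $n\ge1$.
\begin{enumerate}
\item $P_\sigma(\psi)$ is the supremum of $h(\nu)+\int\psi\,d\nu$ over the invariant probability measures with $\psi\in L^1(\nu)$, and also over the ergodic ones carried by finitely many symbols. It differs from $\log\sum_a\sup_{[a]}e^\psi$ by at most $K$.
\item If $P_\sigma(\psi)<\infty$, the operator $L_\psi f(x)=\sum_ae^{\psi(ax)}f(ax)$ on $\Lip_\theta$ has the simple eigenvalue $e^{P_\sigma(\psi)}$, and the rest of its spectrum lies in a smaller disc. There are an eigenfunction $f_\psi\asymp1$ and an ergodic Gibbs measure, with $\nu_\psi[w]\asymp\exp(\psi_{|w|}(x)-|w|P_\sigma(\psi))$ for $x\in[w]$. The constants depend only on $K$ and $\theta$.
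\item If $P_\sigma(\psi)<\infty$, only $\nu_\psi$ can attain the supremum in (1), and it does so if $\psi\in L^1(\nu_\psi)$.
\end{enumerate}
\end{teo}

\subsection{The Teichm\"uller flow and invariant measures}

Let $\H$ be a stratum of translation surfaces, possibly with marked points, and let $\H_1$ be its area one locus. We fix the closure $\M\subset\H_1$ of an $\mathrm{SL}(2,\R)$-orbit, for instance a connected component of $\H_1$. The Teichm\"uller flow is the action of $g_t=\mathrm{diag}(e^t,e^{-t})$.

A tangent vector to $\H$ at $z$ is a complex relative cohomology class $v$. Its Avila--Gou\"ezel--Yoccoz norm is
\[
\|v\|_z=\sup_\kappa\frac{|v(\kappa)|}{|\mathrm{hol}_z(\kappa)|},
\]
where $\kappa$ ranges over the saddle connections of $z$. This norm is continuous \cite{agy}, and $\dist$ denotes the associated path distance on $\H_1$. The formula shows that the flow has unit speed and that $g_t$ is $e^{2|t|}$-Lipschitz. It also shows that
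\begin{equation}\label{mono}
t\mapsto\|Dg_tv\|\ \text{ is non-decreasing for real $v$, non-increasing for imaginary $v$.}
\end{equation}

Fix $0<\alpha\le1$. Our potentials and observables belong to the Banach space $\Ca$ of functions $\phi:\M\to\R$ with
\[
\|\phi\|=\sup|\phi|+\sup_{z\ne z'}\frac{|\phi(z)-\phi(z')|}{\dist(z,z')^\alpha}<\infty.
\]
Let $\sys(z)$ be the length of the shortest saddle connection. The function $\log\sys$ is $1$-Lipschitz and the sets $\{\sys\ge c\}$ are compact. Hence the functions
\[
\chi_k=\min\{1,\max\{0,k+\log\sys\}\}
\]
have compact support, satisfy $\|\chi_k\|\le2$, and equal $1$ on any given compact set when $k$ is large.

Let $\widehat\H$ be the finite cover of $\H$ obtained by marking an outgoing horizontal separatrix. It is a manifold. By \cite{em,emm}, $\M$ is properly immersed, is given in period coordinates by real linear equations and the area condition, and is the support of an ergodic invariant probability measure of Lebesgue class. Lift $\M$ to $\widehat\H$, separate the sheets that cross, and choose a connected component. This gives a connected manifold $\N$ with a flow $g_t$ and a proper, finite-to-one, equivariant map onto $\M$, with the following properties.
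\begin{enumerate}
\item[(N1)] The cone $\R_+\N$ is properly immersed in $\widehat\H$. In period coordinates it is locally an open subset of a space $V\oplus iV$ with $V$ real.
\item[(N2)] $\N$ carries a $g_t$-ergodic probability measure $\mathfrak m$ of Lebesgue class.
\end{enumerate}
Ergodicity on the cover is Hopf's argument, as in \cite{ve2}. The stable and unstable foliations are linear in the charts, and their tangent vectors at recurrent points are contracted to zero \cite{fo,ag}. So invariant functions are locally constant almost everywhere, and $\N$ is connected.

Every invariant probability measure on $\M$ lifts to $\N$, and the projection preserves entropy. It also preserves escape to infinity, in both directions. We may thus work on $\N$, pulling back functions from $\M$. From now on a \emph{measure} for the flow is an invariant Borel probability measure.

Call a surface \emph{regular} if it has no horizontal or vertical saddle connection. The other surfaces diverge in the past or in the future, so every finite invariant measure is carried by regular surfaces.

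\subsection{Rauzy--Veech induction}

Let $d=\dim_{\mathbb C}\H$ and write $|\lambda|=\sum\lambda_i$ for $\lambda\in\R^d_+$. For an irreducible permutation $\pi$ of $d$ symbols, let $\Theta_\pi$ be the open convex cone of all $\tau\in\R^d$ with
\[
\sum_{i\le k}\tau_i>0>\sum_{\pi(i)\le k}\tau_i\qquad(1\le k<d).
\]
We use the following facts about zippered rectangles \cite{ve1,yo,agy,bo}.
\begin{enumerate}
\item[(R1)] For each permutation associated with $\H$ there is a local homeomorphism from $Z_\pi=\R^d_+\times\Theta_\pi$ to $\widehat\H$, for which $\lambda+i\tau$ are period coordinates. The flow is $(e^t\lambda,e^{-t}\tau)$, and the area is an antisymmetric bilinear form $\langle\lambda,\tau\rangle$.
\item[(R2)] A non-empty path $w$ from $\pi$ to $\pi'$ in the Rauzy diagram has a non-negative matrix $B_w\in\mathrm{GL}(d,\Z)$. We have $B_{ww'}=B_wB_{w'}$, $B_w^{-1}\Theta_\pi\subset\Theta_{\pi'}$ and $|B_w\lambda|\ge|\lambda|+\min\lambda_i$. The data $(\pi,B_w\lambda,B_w\tau)$ and $(\pi',\lambda,\tau)$ represent the same surface. The induction follows $w$ forward from $(\pi,\lambda,\tau)$ if and only if $\lambda\in B_w\R^d_+$, and backward from $(\pi',\lambda,\tau)$ if and only if $\tau\in B_w^{-1}\Theta_\pi$.
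\item[(R3)] The representations of a regular surface form exactly one bi-infinite orbit of the induction. Its forward path contains strongly positive paths arbitrarily far out. Here $w$ is \emph{strongly positive} if all entries of $B_w$ are positive and $B_w^{-1}(\overline{\Theta_\pi}\setminus\{0\})\subset\Theta_{\pi'}$ \cite[Section 4]{agy}.
\end{enumerate}

We lift this structure to $\N$. A \emph{vertex} is a connected component of the fibre product of some $Z_\pi$ and $\R_+\N$ over $\widehat\H$. By (N1) it maps to a convex set $Z_\pi\cap(V\times V)$ by a proper local homeomorphism. We can therefore identify it with this set. For a Rauzy arrow $e$, the part of a vertex where $\lambda\in B_e\R^d_+$ is convex. If it is non-empty, $B_e^{-1}$ carries it into a single vertex, with space $B_e^{-1}V$, and we draw an arrow. In the resulting countable graph (R2) and (R3) still hold, with all cones intersected with the spaces of the vertices. In particular every regular point of $\N$ has a bi-infinite path.

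\subsection{The flow as a suspension}

A \emph{marker} is a path $\gamma=\gamma^-\gamma^+$ in this graph with both $\gamma^\pm$ strongly positive. By (R3) the path of every regular point contains a marker. Let $V$ be the space of the middle vertex and $\pi$ the initial permutation of $\gamma$, and put
\[
\Lambda^+=V\cap B_{\gamma^+}\R^d_+,\qquad\Lambda^-=V\cap B_{\gamma^-}^{-1}\Theta_\pi,
\]
\[
S_\gamma=\{(\lambda,\tau)\in\Lambda^+\times\Lambda^-:|\lambda|=\langle\lambda,\tau\rangle=1\}.
\]
The cones $\Lambda^\pm$ are non-empty and open in $V$, and $S_\gamma$ is relatively compact in the vertex. A regular orbit crosses $S_\gamma$ once for each occurrence of $\gamma$ in its path. By (R2), successive crossings are separated by a time at least $r_0=r_0(\gamma)>0$. The set $U_\gamma=\bigcup_{0<t<r_0}g_tS_\gamma$ is open in $\N$. We call $\fr_\gamma(\mu)=\mu(U_\gamma)/r_0$ the \emph{frequency} of $\gamma$; it is the mean number of crossings per unit time. Every ergodic measure gives positive frequency to some marker, and $\mathfrak m$ does so to all of them.

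Let $\A$ be the set of loops $a$ at the middle vertex such that $\gamma^-a\gamma^+$ begins and ends with $\gamma$ and contains no other occurrence of it. We call them \emph{letters}. In a bi-infinite concatenation of letters, $\gamma$ occurs exactly at the junctions. For a word $u$ of $n$ letters we have $B_u\Lambda^+\subset\Lambda^+$ and $B_u^{-1}\Lambda^-\subset\Lambda^-$. The paths $u\gamma^+$ and $\gamma^-u$ contain at least $n/|\gamma|$ disjoint copies of $\gamma^+$ and $\gamma^-$ respectively. Birkhoff's contraction theorem then gives $\theta<1$ such that
\begin{equation}\label{hilbert}
B_u\Lambda^+\text{ and }B_u^{-1}\Lambda^-\text{ have diameter at most }C\theta^n
\end{equation}
in the Hilbert metrics of $\R^d_+$ and $\Theta$. We will increase $\theta$ finitely many times without comment.

By \eqref{hilbert}, each $x\in\A^\Z$ determines a point $\Pi x=(\lambda(x),\tau(x))\in S_\gamma$, where $\lambda(x)$ depends only on $x_0x_1\cdots$. The roof function
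\[
r(x)=\log|B_{x_0}\lambda(\sigma x)|\ge r_0
\]
satisfies $g_{r(x)}\Pi x=\Pi\sigma x$ and $V_n(r)\le C\theta^n$. We put $r(a)=\sup_{[a]}r$. If $\Pi x$ is regular then its path is $x$, so the coding is injective over regular points. Thus the ergodic measures $\mu$ with $\fr_\gamma(\mu)>0$ are exactly the suspensions of the ergodic measures $\nu$ on $\A^\Z$ with $\int r\,d\nu<\infty$. The correspondence is an isomorphism of flows, $\fr_\gamma(\mu)=1/\int r\,d\nu$, and Abramov's formula gives $h(\mu)=h(\nu)/\int r\,d\nu$.

\begin{lema}\label{finite}
Every measure has entropy at most $d$.
\end{lema}

\begin{proof}
As $u$ ranges over the words of $n$ letters, none of the paths $u\gamma^+$ is a prefix of another. So the projective simplices spanned by the columns of $B_uB_{\gamma^+}$ have disjoint interiors. The volume of such a simplex is inversely proportional to the product of the column norms, hence is at least $ce^{-dr_n(ux)}$. Therefore $P_\sigma(-dr)\le0$. Apply Theorem \ref{shift}(1) and the ergodic decomposition.
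\end{proof}

\begin{lema}\label{orbits}
Let $x,y\in\A^\Z$, $n\ge0$ and $k\ge1$. Then $\dist(g_t\Pi x,g_t\Pi y)^\alpha\le C\theta^n$ in each of the following cases:
\begin{enumerate}
\item $x_i=y_i$ for all $i\ge-n$, and $t\ge0$;
\item $x_i=y_i$ for all $i<k+n$, and $t\le r_k(x)$.
\end{enumerate}
\end{lema}

\begin{proof}
In case (1) the points $\Pi x$ and $\Pi y$ have the same $\lambda$. The segment joining them lies in the area one locus and in a fixed compact subset of the vertex. It is imaginary and has length at most $C\theta^n$ by \eqref{hilbert}. Now use \eqref{mono}.

In case (2) write $\Pi\sigma^kx=(\lambda,\tau)$ and $\Pi\sigma^ky=(\lambda',e^s\tau)$. By \eqref{hilbert}, the numbers $\|\lambda-\lambda'\|$, $|s|$ and $|r_k(x)-r_k(y)|$ are at most $C\theta^n$. The segment from $(\lambda,\tau)$ to $g_s\Pi\sigma^ky=(e^s\lambda',\tau)$ is real, has area one and has length at most $C\theta^n$. By \eqref{mono} it does not grow in negative time, and the flow has unit speed. In both cases we finish by replacing $\theta$ with $\theta^\alpha$.
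\end{proof}

If $x_i=y_i$ for $|i|\le n$, we can compare both points with the sequence that has the past of $x$ and the future of $y$. This gives, for $\phi\in\Ca$,
\begin{equation}\label{weak}
\left|\int_0^{r(x)}\phi(g_t\Pi x)\,dt-\int_0^{r(y)}\phi(g_t\Pi y)\,dt\right|\le C\|\phi\|\,r(x_0)\,\theta^n.
\end{equation}
The unbounded factor $r(x_0)$ is the difficulty mentioned in the introduction.

\section{Topological pressure for the Teichm\"uller flow}

We write $\mu_k\to0$ if $\mu_k(K)\to0$ for every compact set $K$.

\begin{defi}
For $\phi\in\Ca$ let $F_\phi(\mu)=h(\mu)+\int\phi\,d\mu$. The \emph{pressure} and the \emph{pressure at infinity} are
\[
P(\phi)=\sup_\mu F_\phi(\mu),\qquad P_\infty(\phi)=\sup_{\mu_k\to0}\ \limsup_{k\to\infty}F_\phi(\mu_k),
\]
with $\sup\emptyset=-\infty$. A measure with $F_\phi(\mu)=P(\phi)$ is an \emph{equilibrium measure}. We put $\htop=P(0)$ and $h_\infty=P_\infty(0)$.
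\end{defi}

The pressure is finite by Lemma \ref{finite}, and it can be computed with ergodic measures. Both pressures are monotone and $1$-Lipschitz for the supremum norm. Adding a function that vanishes at infinity does not change $P_\infty$.

\subsection{The inducing scheme}

Fix a marker $\gamma$ and a number $L>0$. The \emph{reach} of a letter is $\ell(a)=\lfloor r(a)/L\rfloor$. A word $a_0\cdots a_{k-1}$ is \emph{closed} if $\ell(a_i)\le\min\{i,k-1-i\}$ for every $i$. A \emph{block} is a closed word which is not a concatenation of two closed words. Let $\E$ be the set of blocks. Any given letter has reach zero, and so is a block, when $L$ is large. Let
\[
Y=\{x\in\A^\Z:\ell(x_i)\le i\text{ and }\ell(x_{-1-i})\le i\text{ for all }i\ge0\}.
\]
The word read between two visits to $Y$ is closed. Conversely, in a bi-infinite concatenation of closed words every junction is a visit to $Y$. Hence the first return map to $Y$, on the points that return infinitely often in both directions, is the full shift $\E^\Z$. We call it the \emph{tower} $(\gamma,L)$.

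Let $R$ be the induced roof function. It depends only on the future and satisfies $V_n(R)\le C\theta^n$. We put $R(a)=\sup_{[a]}R$ for $a\in\E$. An ergodic measure $\mu$ \emph{lifts} to the tower if it is the suspension of an ergodic measure on $\E^\Z$ with integrable $R$. The lift is unique, since the tower is a first return map.

\begin{lema}\label{lift}
For every $\beta>0$ and all large $L$, each ergodic measure with $\fr_\gamma(\mu)\ge\beta$ has a lift $\nu$ with $\int R\,d\nu\le2/\beta$.
\end{lema}

\begin{proof}
Let $\nu_0$ be the corresponding measure on $\A^\Z$. Then
\[
1-\nu_0(Y)\le2\sum_{i\ge0}\nu_0\{\ell(x_0)>i\}=2\int\ell(x_0)\,d\nu_0\le\frac{2(\beta^{-1}+C)}L.
\]
For large $L$ we get $\nu_0(Y)\ge1/2$, and $\int R\,d\nu=\int r\,d\nu_0/\nu_0(Y)$.
\end{proof}

\begin{lema}\label{holder}
On $\E^\Z$ the function $\Delta_\phi(x)=\int_0^{R(x)}\phi(g_t\Pi x)\,dt$ is cohomologous, by a bounded function, to a function $\Phi_\phi$ of the future. The map $\phi\mapsto\Phi_\phi$ is linear, and
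\[
|\Phi_\phi|\le C\|\phi\|R,\qquad V_n(\Phi_\phi)\le C\|\phi\|\theta^n\quad(n\ge1).
\]
\end{lema}

\begin{proof}
Suppose that $x$ and $y$ have the same blocks in positions $-n,\dots,n$, where $n\ge0$. Consider a letter $a$ of the central block at distance $j$ from the nearer end. Then $r(a)\le L(j+1)$, and the two sequences agree on $j+n$ letters on each side of $a$. By \eqref{weak},
\[
|\Delta_\phi(x)-\Delta_\phi(y)|\le2CL\|\phi\|\sum_{j\ge0}(j+1)\theta^{j+n}\le C'\|\phi\|\theta^n.
\]
We can now use Sinai's construction \cite[Proposition 1.2]{pp}. Let $x^*$ have the same future as $x$ and a fixed constant past. Put $u(x)=\sum_{n\ge0}(\Delta_\phi(\sigma^nx)-\Delta_\phi(\sigma^nx^*))$ and $\Phi_\phi=\Delta_\phi-u+u\circ\sigma$. Then $|u|\le C\|\phi\|$, and the bound on the variations holds with $\sqrt\theta$ in place of $\theta$.
\end{proof}

From now on $\Sigma$ is the one-sided full shift on $\E$, whose invariant measures we identify with those of $\E^\Z$. Let
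\[
\psi_\phi=\Phi_\phi-P(\phi)R.
\]
If $\nu$ is the lift of $\mu$, Abramov's formula gives
\begin{equation}\label{abramov}
h(\nu)+\int\psi_\phi\,d\nu=\big(F_\phi(\mu)-P(\phi)\big)\int R\,d\nu.
\end{equation}
Every ergodic measure carried by finitely many blocks is a lift. Therefore $P_\sigma(\psi_\phi)\le0$ in every tower.

\subsection{Measures close to equilibrium}

The next lemma shows that the choice of the marker does not matter.

\begin{lema}\label{markers}
Let $(\phi_k)$ be bounded in $\Ca$ and let $\mu_k$ be ergodic measures with $P(\phi_k)-F_{\phi_k}(\mu_k)\to0$. If $\mu_k\not\to0$, then $\limsup_k\fr_{\gamma'}(\mu_k)>0$ for every marker $\gamma'$.
\end{lema}

\begin{proof}
Along a subsequence, $\mu_k$ converges vaguely to a non-zero finite invariant measure. The limit is carried by regular points, so it gives positive mass to one of the countably many open sets $U_\gamma$. We may thus assume that $\fr_\gamma(\mu_k)\ge\beta>0$ for all $k$.

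The path of an $\mathfrak m$-typical point contains both $\gamma$ and $\gamma'$ infinitely often. So there is a word $w$ in the letters of $\gamma$ whose path contains $\gamma'$. Choose $L$ so large that the letters of $w$ are blocks and Lemma \ref{lift} applies. Let $\nu_k$ be the lifts, and write $\psi=\psi_{\phi_k}$ and $n=|w|$. The constants below do not depend on $k$.

We have $P_\sigma(\psi)\le0$, $f_\psi\asymp1$, and $\psi_n\ge-C$ on $[w]$. Separating the branch $w$ from the others gives
\[
L^n_{\psi-1_{[w]}}f_\psi(x)\le f_\psi(x)-(1-e^{-1})e^{\psi_n(wx)}f_\psi(wx)\le(1-c)f_\psi(x).
\]
Hence $P_\sigma(\psi-1_{[w]})\le-c'<0$. By the variational principle,
\[
\nu_k[w]\ge c'+h(\nu_k)+\int\psi\,d\nu_k.
\]
The right-hand side tends to $c'$ by \eqref{abramov}. Finally, $\fr_{\gamma'}(\mu_k)\ge\nu_k[w]/\int R\,d\nu_k\ge\beta\nu_k[w]/2$.
\end{proof}

A bounded set $\U\subset\Ca$ has a \emph{uniform gap} if there are no sequences $\phi_k\in\U$ and $\mu_k\to0$ with $P(\phi_k)-F_{\phi_k}(\mu_k)\to0$. If $P(\phi)>P_\infty(\phi)$, a small ball around $\phi$ has a uniform gap.

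\begin{prop}\label{tower}
Let $\U$ have a uniform gap and let $\gamma$ be any marker. For all large $L$ there are $\ve,C>0$ such that, for every $\phi\in\U$,
\begin{equation}\label{tail}
P_\sigma(\psi_\phi)=0\qquad\text{and}\qquad\sum_{a\in\E}\sup_{[a]}e^{\psi_\phi+\ve R}\le C.
\end{equation}
The Gibbs measure of $\psi_\phi$ is the lift of an equilibrium measure of $\phi$.
\end{prop}

\begin{proof}
By Lemma \ref{markers} there is $\ve\in(0,1)$ such that $\fr_\gamma(\mu)\ge\ve$ whenever $\mu$ is ergodic, $\phi\in\U$ and $F_\phi(\mu)\ge P(\phi)-\ve$. For large $L$ all these measures lift, with $\int R\,d\nu\le2/\ve$. Letting $F_\phi(\mu)\to P(\phi)$ in \eqref{abramov} gives $P_\sigma(\psi_\phi)=0$.

Let $\E'$ be the set of blocks on whose cylinder $R>2/\ve$. An ergodic measure $\nu$ carried by finitely many of them has $\int R\,d\nu>2/\ve$. So it is the lift of a measure with $F_\phi(\mu)<P(\phi)-\ve$, and \eqref{abramov} gives
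\[
h(\nu)+\int(\psi_\phi+\ve R)\,d\nu<0.
\]
Theorem \ref{shift}(1), applied to the full shift on $\E'$, bounds the sum over $\E'$ in \eqref{tail}. On the other blocks $R$ is bounded, so their sum is bounded because $P_\sigma(\psi_\phi)=0$.

In particular $R$ and $\psi_\phi$ are integrable for the Gibbs measure. The last claim follows from Theorem \ref{shift}(3) and \eqref{abramov}.
\end{proof}

\section{Phase transitions}

A \emph{phase transition} is a point at which the pressure fails to be real analytic. We can now say exactly where these points are.

\begin{teo}\label{main}
Let $\M$ be an $\mathrm{SL}(2,\R)$-orbit closure and let $\phi\in\Ca$.
\begin{enumerate}
\item The potential $\phi$ has at most one equilibrium measure. If it exists, it is ergodic, has full support, and is the suspension of a Gibbs measure on a full shift.
\item If $P(\phi)>P_\infty(\phi)$, then $P$ is real analytic on a neighbourhood of $\phi$ in $\Ca$ and $\phi$ has an equilibrium measure $\mu_\phi$. Moreover, there are $C,c>0$ such that for all $f_1,f_2\in\Ca$ and $t\ge0$,
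\begin{equation}\label{mixing}
\left|\int f_1\cdot f_2\circ g_t\,d\mu_\phi-\int f_1\,d\mu_\phi\int f_2\,d\mu_\phi\right|\le Ce^{-ct}\|f_1\|\,\|f_2\|.
\end{equation}
\item If $P(\phi)=P_\infty(\phi)$, then for each $\ve>0$ there is $k$ such that $t\mapsto P(\phi+t\chi_k)$ has a phase transition in $[0,\ve]$.
\end{enumerate}
Consequently, $P$ is real analytic exactly on the set $\{P>P_\infty\}$. This set is open and dense in $\Ca$.
\end{teo}

The inequality \eqref{mixing} is proved in Section 5. The rest follows from the next three lemmas.

\begin{lema}
Part (1) of Theorem \ref{main} holds.
\end{lema}

\begin{proof}
Almost every ergodic component of an equilibrium measure is an equilibrium measure. So it suffices to compare two ergodic ones, $\mu$ and $\mu'$. Fix a marker $\gamma$. By Lemma \ref{markers}, applied to constant sequences, both measures give it positive frequency. Hence both lift to the tower $(\gamma,L)$ for all large $L$. By \eqref{abramov} the lifts satisfy
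\[
h(\nu)+\int\psi_\phi\,d\nu=0\ge P_\sigma(\psi_\phi).
\]
By Theorem \ref{shift}(3), both are the Gibbs measure of $\psi_\phi$. Thus $\mu=\mu'$.

Every word of letters is a word of blocks for large $L$. So the measure induced by $\mu$ on $\A^\Z$ has full support. The orbits through $\Pi(\A^\Z)$ have full $\mathfrak m$-measure and are therefore dense. Hence $\mu$ has full support.
\end{proof}

\begin{lema}
If $P(\phi)>P_\infty(\phi)$, then $\phi$ has an equilibrium measure and $P$ is real analytic near $\phi$.
\end{lema}

\begin{proof}
Apply Proposition \ref{tower} to a small ball $\U$ around $\phi$. This gives the equilibrium measure. For complex $\phi'\in\Ca\oplus i\Ca$ and $s\in\mathbb C$ consider
\[
L(\phi',s)f=\sum_{j\ge0}\frac1{j!}L_{\psi_\phi}\big((\Phi_{\phi'}-sR)^jf\big).
\]
By Lemma \ref{holder}, the $j$-th term has norm on $\Lip_\theta$ at most
\[
C\,\frac{j+1}{j!}\,\big(C(\|\phi'\|+|s|)\big)^j\sum_{a\in\E}R(a)^j\sup_{[a]}e^{\psi_\phi}.
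\]
By \eqref{tail} the series converges for small $(\phi',s)$. So $L(\phi',s)$ is holomorphic, and so is its leading eigenvalue, which is simple and isolated. For real parameters the logarithm of this eigenvalue is $P_\sigma(\psi_\phi+\Phi_{\phi'}-sR)$. Its derivative in $s$ at the origin is $-\int R\,d\nu_{\psi_\phi}\ne0$. By Proposition \ref{tower} it vanishes at $s=P(\phi+\phi')-P(\phi)$, which depends continuously on $\phi'$. The implicit function theorem shows that this dependence is analytic.
\end{proof}

\begin{lema}
Part (3) of Theorem \ref{main} holds, and $\{P>P_\infty\}$ is open and dense.
\end{lema}

\begin{proof}
Suppose that $P(\phi)=P_\infty(\phi)$. Choose $\mu$ with $F_\phi(\mu)>P(\phi)-\ve/2$, and then $k$ with $\int\chi_k\,d\mu>1/2$. We obtain
\[
P(\phi+\ve\chi_k)>P(\phi)=P_\infty(\phi+\ve\chi_k).
\]
This proves density. For $t\le0$ we have $P_\infty(\phi)\le P(\phi+t\chi_k)\le P(\phi)$. So the function is constant on $(-\infty,0]$ but not on $(-\infty,\ve]$, which proves (3). Openness follows from the Lipschitz property of the two pressures.
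\end{proof}

For potentials vanishing at infinity the whole pressure function can be described. The hypothesis $h_\infty>-\infty$ only says that some sequence of measures escapes to infinity. It holds whenever $\M$ contains a Teichm\"uller curve, because the geodesic flow of a cusped hyperbolic surface has such sequences. In particular it holds on every component of a stratum.

\begin{teo}\label{line}
Assume that $h_\infty>-\infty$. Let $\phi\in\Ca$ be positive and vanish at infinity. Then $P(t\phi)\to h_\infty$ as $t\to-\infty$, and there is $t_0\in[-\infty,\infty)$ with the following properties.
\begin{enumerate}
\item On $(t_0,\infty)$ the function $t\mapsto P(t\phi)$ is real analytic and strictly convex. For these $t$ the potential $t\phi$ has a unique equilibrium measure, which is exponentially mixing.
\item For $t\le t_0$ we have $P(t\phi)=h_\infty$. For $t<t_0$ there is no equilibrium measure.
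\end{enumerate}
\end{teo}

\begin{proof}
The function $P(t\phi)$ is non-decreasing, tends to $\infty$ with $t$, and is at least $P_\infty(t\phi)=h_\infty$. For $t<0$ choose $\mu_t$ with $F_{t\phi}(\mu_t)>P(t\phi)-1/|t|$. Then $|t|\int\phi\,d\mu_t$ stays bounded as $t\to-\infty$, so $\mu_t\to0$. Hence $\limsup P(t\phi)\le\limsup h(\mu_t)\le h_\infty$.

Let $t_0=\inf\{t:P(t\phi)>h_\infty\}$. If $t\phi$ had an equilibrium measure $\mu$ for some $t<t_0$, then $P(t_0\phi)\ge h_\infty+(t_0-t)\int\phi\,d\mu>h_\infty$, which is false. This gives (2). Theorem \ref{main} gives (1), except for strict convexity.

Suppose that $P(t\phi)$ is affine on a subinterval of $(t_0,\infty)$. Then two interior points $t\ne t'$ have the same equilibrium measure $\mu$, and the slope is $\beta=\int\phi\,d\mu>0$. Any ergodic measure $\mu'$ lifts to a tower in which Proposition \ref{tower} applies to $\{t\phi,t'\phi\}$. There $\psi_{t\phi}$ and $\psi_{t'\phi}$ have pressure zero and the same Gibbs measure. So their difference $(t-t')(\Phi_\phi-\beta R)$ has bounded Birkhoff sums, and $\int\phi\,d\mu'=\beta$. This then holds for all measures, which is impossible along a sequence $\mu_k\to0$.
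\end{proof}

\section{Exponential mixing}

In this section we prove \eqref{mixing}. Fix $\phi$ with $P(\phi)>P_\infty(\phi)$ and a marker $\gamma$. We take $L$ so large that Proposition \ref{tower} and Lemma \ref{linear} below both apply. Words are now words of blocks.

Let $\nu$ be the Gibbs measure of $\psi=\psi_\phi$, and let $\overline R=\int R\,d\nu$. The normalised operator $\L f=f_\psi^{-1}L_\psi(f_\psi f)$ has the form
\[
\L^nf(x)=\sum_{|u|=n}p_u(x)f(ux),\qquad\sum_{|u|=n}p_u=1.
\]
It preserves $\nu$, and $|\log p_u(x)-\log p_u(y)|\le C\theta^{|x\wedge y|}$. By \eqref{tail}, $\sum_a\nu[a]e^{\ve R(a)}<\infty$. We need to estimate the operators $\L_sf=\L(e^{-sR}f)$.

\subsection{Non-integrability}

Let $W$ be the quotient of $V$ by the kernel of the area form on $V$. It is a symplectic space of dimension $q\ge2$, on which the matrices $B_u$ act symplectically. Fix a Euclidean norm on $W$ and a vector $\tau_0\in\Lambda^-$. Let $\xi(x)\in W$ be the class of $\lambda(x)/\langle\lambda(x),\tau_0\rangle$. Let $\eta_u\in W$ be the unit vector on the ray of $B_u^{-1}\tau_0$. By relative compactness of $S_\gamma$,
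\[
|\xi(x)|\asymp1,\qquad\langle\xi(x),\eta_u\rangle\asymp1.
\]
Define
\[
T_u(x)=\log\langle B_u\xi(x),\tau_0\rangle=R_{|u|}(ux)+Q(ux)-Q(x),
\]
where $Q=\log\langle\lambda,\tau_0\rangle\in\Lip_\theta$. We measure distances and cylinders by
\[
D(x,y)=|\xi(x)\wedge\xi(y)|\asymp|\xi(x)-\xi(y)|,\qquad\delta(u)=\sup_{x,y\in[u]}D(x,y).
\]
The pseudo-distance $D$ ignores the kernel of the area form, along which $T_u$ does not vary.

\begin{lema}\label{linear}
For large $L$ there are words $e_1,\dots,e_q,e'_1,\dots,e'_q$ of a common length $k$ such that the following hold for all words $u,w$ and blocks $a$.
\begin{enumerate}
\item $|T_u(x)-T_u(y)|\le CD(x,y)$.
\item $\delta(u)\le C\theta^{|u|}$, $\ \delta(uw)\le C\theta^{|u|}\delta(w)$, and $\ \delta(ua)\ge ce^{-4R(a)}\delta(u)>0$.
\item If $x^i\in[we_i]$ and $u_j$ ends with $e'_j$, for $1\le i,j\le q$, then for some $i,i',j,j'$,
\[
\big|T_{u_j}(x^i)-T_{u_{j'}}(x^i)-T_{u_j}(x^{i'})+T_{u_{j'}}(x^{i'})\big|\ge c\,\delta(w).
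\]
\end{enumerate}
\end{lema}

\begin{proof}
Since $T_u(x)-T_u(y)=\log(\langle\xi(x),\eta_u\rangle/\langle\xi(y),\eta_u\rangle)$, we have (1).

By (N2), $\Pi(\A^\Z)$ is dense in $S_\gamma$. So we can find $q$ points in it whose vectors $\lambda$ project to a basis of $W$, and whose vectors $\tau$ do too. Let $e_i$ be the first $k$ letters of the future of the $i$-th point, and $e_i'$ the last $k$ letters of its past. Take $k$ large, and then $L$ so large that all these letters are blocks. By \eqref{hilbert}, for any $y^i\in[e_i]$ the vectors $\xi(y^i)$ form a basis of $W$, and so do the vectors $\eta_{u_j}$. Both bases have determinant bounded away from zero. The same is then true of the induced bases of $\bigwedge^2W$.

The matrix $B_u$ is non-negative and the entries of $\lambda(x)$ are bounded below. Together with $\xi(ux)=e^{-T_u(x)}B_u\xi(x)$, this shows that its norm on $W$ satisfies $\|B_u\|\asymp e^{T_u(x)}\asymp e^{R_{|u|}(ux)}$. Consequently $\|B_{uw}\|\asymp\|B_u\|\|B_w\|$, and
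\[
D(ux,uy)\asymp\frac{|B_u\xi(x)\wedge B_u\xi(y)|}{\|B_u\|^2}.
\]
Testing on the basis $\xi(y^i)\wedge\xi(y^{i'})$ gives
\begin{equation}\label{wedge}
\delta(u)\asymp\frac{\|\bigwedge^2B_u\|}{\|B_u\|^2}\asymp\max_{i,i'}D(uy^i,uy^{i'}).
\end{equation}
The first bound in (2) is \eqref{hilbert}. The second follows from it, since \eqref{wedge} gives $\delta(uw)\le C\delta(u)\delta(w)$. The third follows from \eqref{wedge} and from $\|B_a^{-1}\|\asymp\|B_a\|\asymp e^{R(a)}$, which holds because $B_a$ is symplectic.

For (3), use \eqref{wedge} to choose $i,i'$ with $D(x^i,x^{i'})\ge c\delta(w)$. Write $\xi=\xi(x^i)$, $\xi'=\xi(x^{i'})$, $\eta=\eta_{u_j}$ and $\eta'=\eta_{u_{j'}}$. The expression in (3) is the absolute value of the logarithm of
\[
\frac{\langle\xi,\eta\rangle\langle\xi',\eta'\rangle}{\langle\xi,\eta'\rangle\langle\xi',\eta\rangle}=1+\frac{\langle\xi\wedge\xi',\eta\wedge\eta'\rangle}{\langle\xi,\eta'\rangle\langle\xi',\eta\rangle}.
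\]
So it is comparable to $|\langle\xi\wedge\xi',\eta\wedge\eta'\rangle|$. The pairing on $\bigwedge^2W$ is non-degenerate, so this is at least $c|\xi\wedge\xi'|$ for some $j,j'$.
\end{proof}

\subsection{The Dolgopyat estimate}

\begin{prop}\label{dolgo}
There are $b_0,C,c>0$ such that $\|\L_{ib}^n\|_\theta\le C|b|^Ce^{-cn}$ for all $n\ge0$ and all real $b$ with $|b|\ge b_0$.
\end{prop}

We work with $\K^nf(x)=\sum_{|u|=n}p_u(x)e^{-ibT_u(x)}f(ux)$. This is conjugate to $\L^n_{ib}$ by the multiplication by $e^{ibQ}$, which has norm at most $C|b|$. Put
\[
\rho(x,y)=|b|\,\delta(x\wedge y)+\theta^{|x\wedge y|}.
\]
By Lemma \ref{linear} there are $C_0,C_1\ge1$ such that $\rho(ux,uy)\le C_0\theta^{|u|}\rho(x,y)$ and, whenever $\rho=\rho(x,y)\le1$,
\[
p_u(y)\le e^{C_1\rho}p_u(x),\qquad\big|p_u(x)e^{-ibT_u(x)}-p_u(y)e^{-ibT_u(y)}\big|\le C_1\rho\,p_u(x).
\]
Let $A=2C_1+3$. A pair of bounded functions $(f,G)$ with $G>0$ is \emph{admissible} if $|f|^2\le G$ and, whenever $\rho=\rho(x,y)\le1$,
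\[
|f(x)-f(y)|\le A\rho\sqrt{G(x)},\qquad G(y)\le e^{A\rho}G(x).
\]

Fix $\kappa_0\in(0,1)$ so small that $|b|D(x,y)\le\kappa_0$ implies $|b||T_u(x)-T_u(y)|\le1/2$. A \emph{stopping word} is a word $w$ with $|b|\delta(w)\le\kappa_0$ such that no proper prefix has this property. For large $|b|$ the stopping words are non-empty, have length at most $C\log|b|$, and their cylinders partition $\Sigma$.

Let $M$ be a large constant, independent of $b$. A stopping word is \emph{good} if its last block $a$ has $R(a)\le M$. By Lemma \ref{linear}(2), for a good word $w$,
\begin{equation}\label{good}
|b|\delta(w)\ge|b|\delta(we_i)\ge ce^{-4M}.
\end{equation}
Let $m$ be the least integer with $\theta^m\le e^{-5M}$, so that $m\le CM$. Choose words $u_j$ of length $m$ ending with $e'_j$, and put $\beta=e^{-10M}\min_j\inf p_{u_j}>0$. In the proof of the next lemma the constants do not depend on $M$.

\begin{lema}\label{cancel}
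Let $M$ be large and $(f,G)$ admissible. One can choose an index $i(w)$ for each good stopping word $w$ so that $(\K^mf,\omega\L^mG)$ is admissible, where $\omega=1-\beta$ on $\bigcup_w[we_{i(w)}]$ and $\omega=1$ elsewhere.
\end{lema}

\begin{proof}
Write $f'=\K^mf$. By the Cauchy--Schwarz inequality, $|f'|^2\le\L^mG$. We claim that for each good $w$ there is $i$ such that $|f'|^2\le(1-\beta)\L^mG$ on $[we_i]$.

If not, there are points $x^i\in[we_i]$ with $|f'(x^i)|^2>(1-\beta)H_i^2$, where $H_i^2=\L^mG(x^i)$. Put $z_{i,u}=e^{-ibT_u(x^i)}f(ux^i)$. The average of these numbers with weights $p_u(x^i)$ is $f'(x^i)$, so
\[
\sum_up_u(x^i)\Big(|z_{i,u}-f'(x^i)|^2+G(ux^i)-|z_{i,u}|^2\Big)=H_i^2-|f'(x^i)|^2<\beta H_i^2.
\]
As $|z_{i,u}|^2\le G(ux^i)$, the numbers $z_{ij}=z_{i,u_j}$ satisfy
\[
|z_{ij}-f'(x^i)|\le e^{-5M}H_i,\qquad G(u_jx^i)\le|z_{ij}|^2+e^{-10M}H_i^2.
\]
It follows that $z_{ij}/z_{ij'}=1+O(e^{-5M})$ and that $G(u_jx^i)\le4|f(u_jx^i)|^2$. Since $\rho(u_jx^i,u_jx^{i'})\le2C_0\theta^m$, admissibility gives
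\[
f(u_jx^{i'})/f(u_jx^i)=1+O(e^{-5M}).
\]
Take the indices given by Lemma \ref{linear}(3), and let $X$ be the sum of four terms appearing there. Computing $z_{ij}z_{i'j'}/(z_{ij'}z_{i'j})$ in two ways, we find $e^{ibX}=1+O(e^{-5M})$. But $ce^{-4M}\le|bX|\le1$, by \eqref{good} and the choice of $\kappa_0$. For large $M$ this is a contradiction, and the claim follows.

It remains to check regularity. Let $\rho=\rho(x,y)\le1$, and take $M$ so large that $e^{C_1}AC_0\theta^m\le1$. Then
\begin{align*}
|f'(x)-f'(y)|&\le(C_1+e^{C_1}AC_0\theta^m)\,\rho\,\L^m\sqrt G\,(x)\le A\rho\sqrt{\omega(x)\L^mG(x)},\\
\L^mG(y)&\le e^{(C_1+1)\rho}\L^mG(x).
\end{align*}
If $\omega(x)\ne\omega(y)$, then $x\wedge y$ is a prefix of some $we_{i(w)}$. By \eqref{good} we get $\rho\ge\beta$, and so $\omega(y)\le e^{2\rho}\omega(x)$.
\end{proof}

Let $\|f\|_\theta\le1$, so that $(f,1)$ is admissible. Applying Lemma \ref{cancel} $n$ times produces functions $\omega_1,\dots,\omega_n$. Since $\L$ is dual to composition with $\sigma$,
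\begin{equation}\label{product}
\int|\K^{mn}f|^2\,d\nu\le\int\prod_{j=1}^n\omega_j(\sigma^{mj}x)\,d\nu(x).
\end{equation}

\begin{lema}\label{stop}
For large $M$ and $n\ge C\log|b|$, the right-hand side of \eqref{product} is at most $Ce^{-cn}$.
\end{lema}

\begin{proof}
Define $t_j=t_j(x)$ by requiring $x_{mj}\cdots x_{t_j-1}$ to be a stopping word. These are stopping times for the process $x_0,x_1,\dots$, and $t_j\le2mn$ for $j\le n$.

Suppose that $t_j=t_{j'}=t$ with $j<j'$. Write the two stopping words as $uwa$ and $wa$, where $a=x_{t-1}$. By Lemma \ref{linear}(2),
\[
\kappa_0<|b|\delta(uw)\le C\theta^{m(j'-j)}|b|\delta(w)\le C\theta^{m(j'-j)}e^{4R(a)}\kappa_0.
\]
Hence the value $t$ is taken by at most $C_2R(x_{t-1})$ indices $j$, with $C_2$ independent of $M$. So the number of $j\le n$ whose stopping word is not good is at most $C_2Z$, where
\[
Z=\sum_{t<2mn}R(x_t)1_{\{R(x_t)>M\}}.
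\]
The Gibbs property gives $\nu[wa]\le C\nu[w]\nu[a]$. Using the exponential moment of $R$ we obtain $\int e^{\ve Z/2}d\nu\le(1+Ce^{-\ve M/2})^{2mn}$. Therefore
\[
\nu\{C_2Z>n/2\}\le\exp\Big(2Cmne^{-\ve M/2}-\frac{\ve n}{4C_2}\Big).
\]
Since $m\le CM$, this is at most $e^{-cn}$ once $M$ is large. We now fix $M$.

Call $t$ a \emph{good time} if $t=t_j$ for some $j\le n$ and $R(x_{t-1})\le M$. This depends only on $x_0,\dots,x_{t-1}$. Let $s_1$ be the first good time, and $s_{l+1}$ the first good time not smaller than $s_l+k$. If $C_2Z\le n/2$, there are at least $n/(2C_2M)$ good times. In that case $s_N<\infty$ for $N=\lfloor n/(2C_2Mk)\rfloor$.

At time $s_l$ take the least $j$ with $t_j=s_l$, and let $w$ be its stopping word. Say that the $l$-th trial succeeds if the next $k$ blocks spell the word $e_{i(w)}$ used to define $\omega_j$. A success implies $\omega_j(\sigma^{mj}x)=1-\beta$, and different trials use different $j$. The outcome is known by time $s_{l+1}$. Given the blocks before $s_l$, success has probability at least $c_*>0$, by the Gibbs property. Successive conditioning bounds the integral in \eqref{product} by $e^{-cn}+(1-c_*\beta)^N$.
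\end{proof}

\begin{proof}[Proof of Proposition \ref{dolgo}]
The bounds on the variations of $p_u$ and $T_u$ give
\[
\|\K^jf\|_\theta\le C(|b|\sup|f|+\theta^j\|f\|_\theta).
\]
Let $\|f\|_\theta\le1$ and $n\ge C\log|b|$, and put $f_n=\K^{mn}f$. Then $\|f_n\|_\theta\le C|b|$. By Lemma \ref{stop} and the spectral gap of $\L$,
\[
\sup|\K^nf_n|\le\sup\L^n|f_n|\le\int|f_n|\,d\nu+C|b|e^{-cn}\le C|b|e^{-cn}.
\]
Applying the first inequality again gives $\|\K^{(m+2)n}f\|_\theta\le C|b|^2e^{-cn}$. The remaining exponents are covered by $\|\K^j\|_\theta\le C|b|$, at the cost of a larger power of $|b|$.
\end{proof}

\subsection{Decay of correlations}

\begin{lema}\label{resolvent}
There is $\ve_1>0$ such that $(1-\L_s)^{-1}$ is holomorphic on the strip $|\re s|\le\ve_1$, except for a simple pole at $0$ with residue $f\mapsto\overline R^{-1}\int f\,d\nu$. Its norm grows at most polynomially in this strip.
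\end{lema}

\begin{proof}
For $|\re s|\le\ve/2$ the family $\L_s$ is holomorphic, and $\|\L_s^n\|_\theta\le C(1+|s|)C^n$. Consider the two half-discs of radius $\ve/2$ centred at $ib$ whose diameter is on the imaginary axis. Apply the two-constants theorem to the subharmonic function $\log\|\L_s^n\|_\theta$ on them, using Proposition \ref{dolgo} on the diameter. This gives $\|\L^n_s\|_\theta\le C|b|^Ce^{-cn/2}$ for $s=\re s+ib$, with $|b|\ge b_0+1$ and $|\re s|$ smaller than a fixed constant.

For every real $b\ne0$ the operator $\L_{ib}$ is quasi-compact, with spectral radius at most $1$ \cite{ad}. Suppose that $\L_{ib}f=zf$ with $|z|=1$ and $f\ne0$. Then $|f|\le\L|f|$, so $|f|$ is constant and $e^{-ibR}f=z\,f\circ\sigma$. Hence $\L_{ijb}f^j=z^jf^j$ for all $j\ge1$, contradicting Proposition \ref{dolgo}. So the spectral radius is less than $1$. Near $s=0$ the leading eigenvalue is $1-\overline Rs+O(s^2)$. A compactness argument completes the proof.
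\end{proof}

\begin{proof}[Proof of \eqref{mixing}]
We may assume that $\|f_1\|,\|f_2\|\le1$ and $\int f_2\,d\mu_\phi=0$. Let $\Cor(t)$ be the correlation in \eqref{mixing}. We first reduce to the suspension semi-flow over $(\Sigma,\nu)$. Let $t'\ge1$, let $x^*$ be as in Lemma \ref{holder}, and define
\[
v(x,u)=f_1(g_{u+t'}\Pi x^*),\qquad w(x,u)=f_2(g_{u+t'}\Pi x^*)\qquad(0\le u<R(x)).
\]
If $R_j(x)\le t'$, then by Lemma \ref{orbits}(1) replacing $x^*$ with $x$ changes these values by at most $C\theta^j$. The set of $(x,u)$ with $R_j(x)>t'$ has measure at most $C^je^{-\ve t'/2}$. Taking $j$ to be a small multiple of $t'$, we see that $v$ and $w$ are within $Ce^{-ct'}$ of $f_1\circ g_{t'}$ and $f_2\circ g_{t'}$ in $L^1$. Subtract from $w$ its mean. The correlation $\Cor'$ of $v$ and $w$ under the semi-flow then satisfies
\[
|\Cor(t)-\Cor'(t)|\le Ce^{-ct'}\qquad(t\ge0).
\]
By Lemma \ref{orbits}(2), $|v(x,u)-v(y,u)|\le Ce^{2t'}\theta^{|x\wedge y|}$ whenever $x_0=y_0$ and both values are defined.

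Put $v_s(x)=\int_0^{R(x)}e^{su}v(x,u)\,du$ and $w_s(x)=\int_0^{R(x)}e^{-su}w(x,u)\,du$. As in \cite{po}, we split orbits according to the number of returns to the base. For small positive $\re s$ this gives
\[
\overline R\int_0^\infty e^{-st}\Cor'(t)\,dt=J(s)+\int w_s\cdot(1-\L_s)^{-1}\L_sv_s\,d\nu,
\]
where
\[
J(s)=\int\!\!\int_{0\le u\le u'\le R(x)}e^{-s(u'-u)}v(x,u)w(x,u')\,du\,du'\,d\nu(x).
\]
By the exponential moment of $R$, on the strip $|\re s|\le\ve/4$ the functions $J$, $w_s\in L^1(\nu)$ and $\L_sv_s\in\Lip_\theta$ are holomorphic. The first two are bounded there, and $\|\L_sv_s\|_\theta\le Ce^{2t'}(1+|s|)$. The residue at $0$ vanishes because $\int w_0\,d\nu=0$. By Lemma \ref{resolvent}, after decreasing $\ve_1$, the Laplace transform of $\Cor'$ is holomorphic on $|\re s|\le\ve_1$. It is bounded there by $Ce^{2t'}(1+|s|)^p$ for some integer $p$.

Let $\vartheta$ be a smooth probability density supported in $[0,1]$, and let $\vartheta_\zeta(t)=\zeta^{-1}\vartheta(t/\zeta)$ for $0<\zeta<1$. On the strip, the Laplace transform of $\vartheta_\zeta$ is at most $C\zeta^{-p-2}(1+|s|)^{-p-2}$. Moving the contour in the inversion formula to $\re s=-\ve_1$ gives
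\[
|\Cor'*\vartheta_\zeta(t)|\le Ce^{2t'}\zeta^{-p-2}e^{-\ve_1t}.
\]
Since the flow has unit speed, $|\Cor-\Cor*\vartheta_\zeta|\le\zeta^\alpha$. Altogether, for $t\ge1$,
\[
|\Cor(t)|\le C\big(\zeta^\alpha+e^{-ct'}+e^{2t'}\zeta^{-p-2}e^{-\ve_1t}\big).
\]
For large $t$ take $\zeta=e^{-t'}$ and $t'=\ve_1t/(p+5)$. This completes the proof of Theorem \ref{main}.
\end{proof}

\section{Examples}

The first example provides an explicit class of potentials to which Theorem \ref{main}(2) applies. The second shows that this class is as large as its definition allows, and that $t_0$ can be finite in Theorem \ref{line}.

\begin{eje}[Small oscillation]\label{small}
We always have $P(\phi)\ge\htop+\inf\phi$ and $P_\infty(\phi)\le h_\infty+\sup\phi$. So Theorem \ref{main}(2) applies whenever
\begin{equation}\label{osc}
\sup\phi-\inf\phi<\htop-h_\infty.
\end{equation}
This is the counterpart of the condition used in \cite{ij} for the positive geodesic flow. Now let $\M$ be a component of a stratum of abelian differentials of genus at least two, without marked points. Then $\htop=d$ by \cite{bg}. We claim that $h_\infty\le d-1$. Thus \emph{every $\phi\in\Ca$ with $\sup\phi-\inf\phi<1$ has a unique equilibrium measure, this measure is exponentially mixing, and the pressure is analytic near $\phi$.}

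To prove the claim, fix $\ve>0$. By \cite[Theorem 1.5]{emr} there is a compact set $K$ with the following property. For large $T$ and all $0\le j\le T$, at most $e^{(d+\ve)T-j}$ closed orbits of length at most $T$ spend at least the fraction $j/T$ of their time outside $K$. Take $k$ with $\chi_k=1$ on $K$, and let $s>d-1+\ve$. Group the closed orbits $o$ by the integer parts of their length $|o|$ and of their time outside $K$. This shows that
\[
\sum_o|o|\exp\Big(-\int_o\chi_k-s|o|\Big)<\infty.
\]
A closed orbit $o$ corresponds to at most $C|o|$ periodic points of a given tower. So $P_\sigma(-\Phi_{\chi_k}-sR)\le0$ in every tower. Every ergodic measure lifts to some tower, and therefore $h(\mu)\le s+\int\chi_k\,d\mu$ for all measures. Hence $h_\infty\le s$, and the claim follows.
\end{eje}

For the second example we need to know the effect of subtracting a large cut-off function.

\begin{lema}\label{cutoff}
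For $\phi\in\Ca$ and $t\ge0$,
\[
\lim_{k\to\infty}P(\phi-t\chi_k)=\max\{P(\phi)-t,\,P_\infty(\phi)\}.
\]
\end{lema}

\begin{proof}
The sequence decreases to a limit $p$, which is at least the right-hand side. Suppose that $p>P_\infty(\phi)$. Since $F_{\phi-t\chi_k}\le F_\phi$, the set $\{\phi-t\chi_k:k\ge1\}$ has a uniform gap. By Proposition \ref{tower}, its equilibrium measures $\mu_k$ lift to a single tower, with $\int e^{\ve R}d\nu_k\le C$. So they give uniformly small mass to the complement of the compact set $\bigcup_{0\le u\le T}g_u\overline{S_\gamma}$ when $T$ is large. Hence $\int\chi_k\,d\mu_k\to1$, and
\[
p=\lim_k\Big(F_\phi(\mu_k)-t\int\chi_k\,d\mu_k\Big)\le P(\phi)-t.\qedhere
\]
\end{proof}

\begin{eje}[One phase transition]\label{one}
Assume that $h_\infty>-\infty$ and fix $\ve>0$. Starting with $\phi_0=0$, define
\[
a_n=P(-\phi_n)-h_\infty,\qquad\phi_{n+1}=\phi_n+a_n\chi_{k_n}.
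\]
Each $\phi_n$ has compact support, so $P_\infty(-\phi_n)=h_\infty$ and $a_n\ge0$. By Lemma \ref{cutoff} we can choose $k_n$ so that $a_{n+1}\le\ve2^{-n-1}$. Let
\[
\phi=(1+\ve)\Big(\lim_{n\to\infty}\phi_n+\ve\sum_{k\ge1}2^{-k}\chi_k\Big).
\]
The limit and the series converge in $\Ca$. The potential $\phi$ is positive, vanishes at infinity, and satisfies
\[
\sup\phi\le(1+\ve)(\htop-h_\infty+2\ve),\qquad P\big(-\phi/(1+\ve)\big)=h_\infty.
\]
In Theorem \ref{line} we therefore have $t_0>-1$. The function $t\mapsto P(t\phi)$ is constant up to $t_0$ and strictly convex and analytic afterwards, so it has exactly one phase transition. Moreover, $-\phi$ has no equilibrium measure. As $\ve$ is arbitrary, the constant $\htop-h_\infty$ in \eqref{osc} cannot be increased.
\end{eje}

\section{Remarks}

\subsection{Quadratic differentials and finite covers}

The proofs of Theorems \ref{main} and \ref{line} use only (N1), (N2) and the proper finite-to-one map from $\N$ to $\M$. All distances were estimated along paths in $\N$. The two theorems therefore hold on connected finite covers of $\M$, with the lifted metric. They also hold on components of strata of quadratic differentials. In that case $\N$ consists of orienting double covers, with the preimages of the singularities marked and a separatrix chosen. The space $V$ is the anti-invariant part of the relative cohomology, $\mathfrak m$ is the Masur--Veech measure, and the norm is computed on the double cover.

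\subsection{What remains open}

The problem in \cite{pps} is posed for the bundle of all quadratic differentials, modulo any non-elementary subgroup of the mapping class group. We have answered it one stratum at a time, for the full group and its subgroups of finite index. Our argument does not cover subgroups of infinite index, where (N2) is not available, and it does not compare measures on different strata. We have also not decided whether an equilibrium measure can be exponentially mixing when $P(\phi)=P_\infty(\phi)$.

\end{document}
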